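# Hom-posets of orientals are universal, and the two higher Stasheff–Tamari orders differ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite simplicial complex is, after barycentric subdivision, a retract of a hom-poset of an oriental. Deciding whether such a hom-poset is nonempty is NP-complete. We deduce that a conjecture of Ara and Maltsiniotis on orientals is false, as is Reiner's conjecture on intervals in higher Bruhat orders. We also show that the two higher Stasheff–Tamari orders differ on the cyclic polytope $C(16,10)$. This disproves the Edelman–Reiner conjecture and contradicts a published proof of it.

## 1. Introduction

We use integer chains in the simplex on a totally ordered set $V$ of $N$ vertices. Positions in an ordered set are counted from $0$. We write $\partial Z=\partial^+Z-\partial^-Z$, where $\partial^+Z$ and $\partial^-Z$ are the sums of the facets of $Z$ omitting a vertex in even and odd position, respectively. We abbreviate $K\cup\{j\}$ to $K+j$.

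Steiner [S] describes the cells of Street's oriental $\mathcal O_{N-1}$ as tables of nonnegative chains. If $x,y$ are the top entries of two parallel $D$-cells, then the $(D+1)$-cells from $x$ to $y$ form the set
$$H(x,y)=\{c\ge0:\ \partial c=y-x\}.$$
There is a $(D+2)$-cell from $c$ to $c'$ exactly when $c'-c=\partial e$ for some $e\ge 0$. We then write $c\preceq c'$.

Number the vertices $0,\dots,N-1$ and extend $w(F)=\min F$ linearly to chains. Every simplex $Z$ of positive dimension satisfies
$$w(\partial Z)\ge1. \tag{1}$$
Hence $\preceq$ is a partial order. We call $H(x,y)$ a *hom-poset*.

Triangulations of the cyclic polytope $C(N,D)$, viewed as sums of simplices, are parallel $D$-cells [KV]. We need them only for even $D$. In that case an *increasing flip* replaces $\partial^-Z\subseteq T$ by $\partial^+Z$, and so changes $T$ to $T+\partial Z$. These flips are the cover relations of the first higher Stasheff–Tamari order $\le_1$. In the second order, $T\le_2T'$ means that the lift of $T$ to $C(N,D+1)$ lies pointwise weakly below the lift of $T'$.

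### Previous results

Three conjectures predict that these structures are well behaved in every dimension.

1. Ara and Maltsiniotis [AM, Introduction] conjectured that the hom-category between any two parallel $i$-cells of an oriental is empty or has both a quasi-initial and a quasi-final object. They proved this for $i=1$. It would imply that every nonempty hom-poset has a least and a greatest element.

2. Edelman and Reiner [ER, Conjecture 2.6] conjectured that $\le_1$ and $\le_2$ coincide, and proved this for $D\le3$. Williams [W1] published a proof for all $D$. For the higher Bruhat orders $B(n,d)$ of Manin and Schechtman [MS], Ziegler [Z] showed that the analogous statement fails in $B(8,3)$.

3. Call an interval *facial* if it consists of all fine refinements of one subdivision. Reiner [Re, Conjecture 6.9] conjectured that every nonfacial open interval of $B(n,d)$ is contractible. This is known for $d=1$ (Björner), for $d=2$ [Mc], and for $n-d=3$ [P]. The same statement is conjectured for the higher Stasheff–Tamari orders (see [RR]), where it is known for $D\le3$ [ER, ERR].

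On the algorithmic side, Marc [Ma] proved that flip *distance* in higher Bruhat orders is NP-complete. Our hardness result concerns comparability itself.

### New results

**Theorem A.** *There are triangulations $T_0,T_1$ of $C(16,10)$ with $T_0\le_2T_1$ and $T_0\not\le_1T_1$.*

This contradicts the main theorem of [W1]. Remark 7 gives a small example showing where that argument appears to fail.

Call a CNF formula $\varphi$ *monotone* if each clause is nonempty and has only positive or only negative literals. Let $\operatorname{Sol}(\varphi)$ be its set of satisfying assignments, ordered coordinatewise. Retracts of posets are taken with respect to order-preserving maps.

**Theorem B.** *From a monotone formula $\varphi$ one can construct, in polynomial time, an integer $g=O(\log|\varphi|)$, triangulations $T_0\le_2T_1$ of $C(8g+8,6g+4)$, and elements $f_0,f_1\in B(4g+4,2g+1)$ with the following properties.*

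1. *$\varphi$ is satisfiable $\iff f_0\le f_1\iff T_0\le_1T_1\iff H(T_0,T_1)\neq\emptyset$.*
2. *$\operatorname{Sol}(\varphi)^{\rm op}$ is a retract of $H(T_0,T_1)$.*

**Corollary C.** *The barycentric subdivision of any finite simplicial complex is a retract of the order complex of a hom-poset of an oriental. In particular, hom-categories of orientals can be disconnected, and the Ara–Maltsiniotis conjecture is false.*

**Corollary D.** *Given two triangulations of a cyclic polytope as lists of simplices, it is NP-complete to decide whether $T_0\le_1T_1$, and also whether $H(T_0,T_1)\ne\emptyset$. Given two inversion sets, it is NP-complete to decide whether the first is below the second in the higher Bruhat order. The dimension is part of the input.*

**Corollary E.** *Some higher Bruhat order, and some first higher Stasheff–Tamari order, contain a disconnected nonfacial open interval. Thus Reiner's conjecture and its Stasheff–Tamari analogue are false. The analogue also fails for $\le_2$.*

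Sections 2–4 embed every higher Bruhat order in an oriental and prove Theorem A. Sections 5 and 6 encode formulas in higher Bruhat orders. No computer calculation is used.

## 2. Consistent functions

Let $E$ be a finite totally ordered set, let $m<|E|$, and let $f$ be a $\{0,1\}$-valued function on the $m$-subsets of $E$. For $|K|=m-1$, the *line $K$* of $f$ is the sequence $f(K+\cdot)=(f(K+j))_{j\in E\setminus K}$. Call $f$ *consistent* if all its lines are monotone.

Write $f\subseteq f'$ for the pointwise order. Write $f\le f'$ if there is a *single-step sequence* from $f$ to $f'$: a sequence of consistent functions, each obtained from the last by changing one value from $0$ to $1$. After complementing subsets, $\le$ is the higher Bruhat order $B(|E|,|E|-m-1)$ [Z].

A function $u$ on $(m-1)$-subsets *orients* $f$ if the line $K$ of $f$ is nondecreasing whenever $u(K)=1$ and nonincreasing whenever $u(K)=0$. A *carrier* of $f$ is a consistent function that orients $f$.

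Let $\Gamma(u)$ be the digraph on $m$-subsets with an arrow $K+i\to K+j$ if $i<j$ and $u(K)=1$, or if $i>j$ and $u(K)=0$. Then $u$ orients $f$ exactly when $f$ does not decrease along arrows.

The following facts go back to [MS, Z]. We include proofs in our notation.

**Lemma 1.** *Let $m\ge1$.*

*(a) Every consistent $f$ has a carrier.*

*(b) If $f\subseteq f'$ have a common carrier $u$, there is a single-step sequence from $f$ to $f'$ all of whose terms are oriented by $u$.*

*(c) The terms of any single-step sequence from $0$ to $1$ have a unique common carrier.*

*Consequently, $f\le f'$ if and only if $f\subseteq f'$ and they have a common carrier.*

*Proof.* (a) Put $u(K)=f(K+\max(E\setminus K))$. This orients $f$. If $e=\max(E\setminus L)$, then the line $L$ of $u$ is the line $L+e$ of $f$ with its last entry repeated. So $u$ is consistent.

(b) It suffices to show that $\Gamma(u)$ is acyclic, since we can then change the values in reverse topological order. We use induction on $|E|$; the cases $m=1$ and $m=|E|$ are clear. Let $e=\max E$ and list the vertices in three classes:
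$$\{K+e:u(K)=0\},\qquad \{J:e\notin J\},\qquad\{K+e:u(K)=1\}.$$
No arrow goes to an earlier class. For arrows meeting the middle class, this is the definition. For arrows on a line $L+e$, it holds because the line $L$ of $u$ is monotone with last entry $u(L+e)$. Each class is acyclic by induction, applied to $u$ and to $u(\cdot+e)$ on $E-e$.

(c) The entries of each line change in order from one end to the other. This determines $u$, and the head of each arrow of $\Gamma(u)$ changes before its tail. If $u(L+i)=u(L+k)\ne u(L+j)$ with $i<j<k$, then $L+i+j$, $L+i+k$ and $L+j+k$ form a directed cycle. This is impossible, so $u$ is consistent.

Finally, (a) and (b) extend any single-step sequence to one from $0$ to $1$, which gives the last assertion. ∎

## 3. From consistent functions to triangulations

Let $h$ be consistent on the $m$-subsets of $V$, and put $D=N-m-2\ge0$. Write $h[Z]=h(V\setminus Z)$. Let $\tau(h)$ be the sum of the $D$-simplices $F$ such that, for every $v\notin F$,
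$$h[F+v]=1\iff v\text{ has even position in }F+v. \tag{2}$$
This is the usual passage from liftings to triangulations; compare [KV, W2]. Put $\mathrm{lo}_D=\tau(0)$ and $\mathrm{hi}_D=\tau(1)$.

**Lemma 2.** *If $h\subseteq h'$ have a common carrier $k$, then*
$$\tau(h')-\tau(h)=\sum_{Z\in\tau(k),\ h[Z]=0,\ h'[Z]=1}\partial Z .$$
*The terms can be added one at a time, each replacing $\partial^-Z$ by $\partial^+Z$.*

*Proof.* By Lemma 1(b) we may assume that $h$ and $h'$ differ at a single $Z$. Only facets of $Z$ are then affected.

Let $v\notin Z$ and $Y=Z+v$. The sequence $(h[Y-y])_{y\in Y}$ is monotone in the direction given by $k[Y]$, both before and after its entry at $y=v$ is changed. So for $z\in Z$, the value $h[Y-z]$ is $k[Y]$ if $z>v$, and $1-k[Y]$ if $z<v$. Deleting $z$ from $Y$ changes the parity of the position of $v$ exactly when $z<v$. Hence $Z-z$ satisfies (2) at $v$ for $h$ (or $h'$) exactly when $Z$ satisfies (2) at $v$ for $k$.

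If $Z\notin\tau(k)$, it follows that no facet of $Z$ occurs in $\tau(h)$ or $\tau(h')$. If $Z\in\tau(k)$, then exactly the facets in $\partial^-Z$ occur in $\tau(h)$, and exactly those in $\partial^+Z$ occur in $\tau(h')$. ∎

In particular, $\partial\,\mathrm{lo}_{D+1}=\partial\,\mathrm{hi}_{D+1}=\mathrm{hi}_D-\mathrm{lo}_D$. So the chains $x\ge0$ for which $x-\mathrm{lo}_D$ is a boundary are parallel cells of the oriental, with lower entries $(\mathrm{lo}_i,\mathrm{hi}_i)$.

For even $D$, Gale's evenness criterion identifies $\mathrm{lo}_D$ with the lower triangulation of $C(N,D)$. By Lemmas 1 and 2, every $\tau(h)$ is then a triangulation, and $h\le h'$ implies $\tau(h)\le_1\tau(h')$.

**Lemma 3.** *If $D$ is even and $h\subseteq h'$ are consistent, then $\tau(h)\le_2\tau(h')$.*

*Proof.* Let $F\in\tau(h)$ and $|Z|=D+2$. We claim that $h[Z]=1$ if all vertices of $Z\setminus F$ have even position in $Z$, and $h[Z]=0$ if they all have odd position.

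Let $\varepsilon$ be the claimed value and let $Z\setminus F=\{y_1<\dots<y_r\}$. We use induction on $r$; the case $r=1$ is (2). For $r\ge2$, choose $x\in F\setminus Z$ and put $Y=Z+x$. The induction hypothesis gives the following.

- If $y_s<x<y_{s+1}$, then $h[Y-y_s]=h[Y-y_{s+1}]=\varepsilon$.
- If $x>y_r$, then $h[Y-y_1]=1-\varepsilon$ and $h[Y-y_r]=\varepsilon$.
- If $x<y_1$, then $h[Y-y_1]=\varepsilon$ and $h[Y-y_r]=1-\varepsilon$.

In each case monotonicity gives $h[Y-x]=\varepsilon$, proving the claim.

Now suppose that the lift of $F\in\tau(h)$ lies strictly above the lift of $F'\in\tau(h')$ at some point. Let $t_v$ be the parameter of $v$ on the moment curve. Subtracting barycentric coordinates gives an affine dependence $(a_v)$ with positive part in $F$, negative part in $F'$, and $\sum a_vt_v^{D+1}>0$. Every dependence is a sum of circuits with compatible signs, so some circuit has the same three properties.

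This circuit is supported on a set $Z$ of $D+2$ points, its signs alternate, and $\sum a_vt_v^{D+1}$ has the sign of its last coefficient. The last position is odd. So the odd-position vertices of $Z$ lie in $F$ and the even-position vertices lie in $F'$. The claim gives $h[Z]=1$ and $h'[Z]=0$, a contradiction. ∎

## 4. Doubling

The map $\tau$ loses information. We prevent this by first doubling each element of the ground set. This is a perturbed form of the Lawrence construction, or Cayley trick.

Let $|E|=n$. Let $V=E\times\{0,1\}$ be ordered lexicographically, with projection $q:V\to E$. For $O\subseteq V$, we regard $qO$ as a multiset.

For a nonempty $P\subseteq E$, let $r_P(j)$ be the least element of $P$ that is at least $j$, or $\max P$ if there is none. This is nondecreasing in $j$. Given a multiset $A$ of fewer than $n$ elements of $E$, *park* its elements one at a time: $j$ occupies $r_P(j)$, where $P$ is the set of places still free. Let $\kappa(A)$ be the final set of occupied places.

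As for ordinary parking functions, $\kappa(A)$ does not depend on the order. To see this, consider consecutive elements $i,j$. If $r_P(i)\ne r_P(j)$, they occupy these two places in either order. If both places equal $x$, they occupy $x$ and $r_{P-x}(x)$ in either order. Also, $\kappa(A)=A$ if $A$ is a set.

For a function $f$ on the $m$-subsets of $E$, put $\hat f(O)=f(\kappa(qO))$. Parking the varying element last shows that the line $K$ of $\hat f$ is the line $\kappa(qK)$ of $f$, with entries possibly repeated or omitted. So $f\mapsto\hat f$ preserves consistency, inclusion and carriers. For consistent $f$ define
$$T(f)=\tau(\hat f),\qquad\text{of dimension } D=2n-m-2 .$$

For $A\subseteq E$, let $q_A:V\to V_A$ identify the two copies of each element of $A$. It induces a chain map that preserves nonnegativity.

**Lemma 4.** *If $|A|\le m$, then $q_AT(f)=\tau(f_A)$, where $f_A(O)=f(\kappa(A\uplus qO))$ for $(m-|A|)$-subsets $O$ of $V_A$. In particular, $q_A\mathrm{lo}_D=\mathrm{lo}_D$.*

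*Proof.* Identify one pair $x,x'$ at a time, and call its image $\bar x$. The function at each stage depends only on the multiset in $E$ underlying its argument.

A $D$-simplex $\bar F$ not containing $\bar x$ has one preimage. The conditions (2) for that preimage at $x$ and $x'$ both equal the condition for $\bar F$ at $\bar x$. Its other conditions also equal those for $\bar F$.

A $D$-simplex $\bar F$ containing $\bar x$ has two preimages of dimension $D$. They are facets of opposite sign of one simplex $Z$, so exactly one of them satisfies the condition involving $Z$. The remaining conditions for either preimage are those for $\bar F$. ∎

Let $\mathcal T_m$ be the set of $D$-chains $x\ge0$ on $V$ for which $x-\mathrm{lo}_D$ is a boundary. If $|J|=m$, then $V_J$ has $D+2$ vertices. Thus $q_Jx=\partial^-V_J+k\,\partial V_J$ for an integer $k$, and nonnegativity forces $k\in\{0,1\}$. Define $\pi x(J)=k$. (Thomas [T] uses a related map from triangulations to higher Bruhat orders.)

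**Lemma 5.** *Let $m\ge1$ and $x,x'\in\mathcal T_m$.*

*(a) $\pi T(f)=f$.*

*(b) If $x'-x=\partial c$ with $c\ge0$, then $\pi x\subseteq\pi x'$.*

*(c) $\pi x$ is consistent.*

*(d) If $x=\mathrm{lo}_D+\partial c$, where $0\le c\le U$ coefficientwise and $U\in\mathcal T_{m-1}$, then $\pi U$ orients $\pi x$.*

*Proof.* Part (a) is Lemma 4 with $A=J$. For (b), note that $\pi x'(J)-\pi x(J)$ is the coefficient of $V_J$ in $q_Jc$.

For (c) and (d), fix $K$ of size $m-1$ and identify $Y=V_K$ with $\{0,\dots,D+2\}$. Write $x=\mathrm{lo}_D+\partial c$ and $q_Kc=\sum c_i(Y-i)$. The line $K$ of $\pi x$ is a subsequence of $(c_{j-1}+c_j)_{1\le j\le D+2}$.

Put $e_i=(-1)^ic_i$. For $i<j$, the coefficient of $Y-i-j$ in $\partial q_Kc$ is $(-1)^{i+j}(e_j-e_i)$. Its coefficient in $\mathrm{lo}_D$ is $1$ if $i$ is odd and $j$ is even, and $0$ otherwise. So $q_Kx\ge0$ gives
$$e_1\le e_3\le\cdots\le e_0\le e_2\le\cdots\le e_1+1 .$$
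These are integers, so either all odd-indexed $e_i$ are equal or all even-indexed $e_i$ are equal. Now $c_{j-1}+c_j$ is the even-indexed one of $e_{j-1},e_j$ minus the odd-indexed one. It is therefore nondecreasing in $j$ in the first case and nonincreasing in the second. This proves (c).

In (d), if $\pi U(K)=1$ then $0\le q_Kc\le\partial^+Y$, so the odd-indexed $e_i$ vanish. If $\pi U(K)=0$, the even-indexed ones vanish. ∎

**Theorem 6 (transfer).** *Let $f_0\subseteq f_1$ be consistent on $m$-subsets, with $m\ge2$ even, and put $T_i=T(f_i)$. Then $T_0\le_2T_1$, and*
$$f_0\le f_1\iff T_0\le_1T_1\iff H(T_0,T_1)\neq\emptyset .$$
*Moreover, fix chains $c_\pm\ge0$ with $\partial c_-=T_0-\mathrm{lo}_D$ and $\partial c_+=\mathrm{hi}_D-T_1$. Then*
$$\rho(c)=\pi(c_-+c+c_+)$$
*is an order-preserving map from $H(T_0,T_1)$ to the set of common carriers of $f_0,f_1$, ordered by $\subseteq$.*

*Proof.* Lemma 3 gives $T_0\le_2T_1$. The chains $c_\pm$ exist by Lemmas 1 and 2.

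For $c\in H(T_0,T_1)$, the chain $U=c_-+c+c_+$ has the same boundary as $\mathrm{lo}_{D+1}$, so $U\in\mathcal T_{m-1}$. By Lemma 5, $\pi U$ is consistent, orients $\pi T_0=f_0$ and $\pi T_1=f_1$, and depends monotonically on $c$.

So $H(T_0,T_1)\neq\emptyset$ implies $f_0\le f_1$, by Lemma 1. If $f_0\le f_1$, then $\hat f_0,\hat f_1$ have a common carrier, and Lemma 2 gives $T_0\le_1T_1$. Finally, the sum of the simplices in a sequence of increasing flips from $T_0$ to $T_1$ lies in $H(T_0,T_1)$. ∎

**Proof of Theorem A.** For $n=8$ and $m=4$ there are consistent $f_0\subseteq f_1$ with $f_0\not\le f_1$. This is Ziegler's theorem on $B(8,3)$ [Z]; Example 10 below gives an explicit pair independently. Theorem 6 applies with $N=16$ and $D=10$. ∎

**Remark 7.** The induction in [W1] lifts subpolytopes through contraction of an edge. Here a subpolytope is a set of vertices whose convex hull is triangulated by the simplices it contains. As I understand Lemma 3.4 of the arXiv version, it asserts that a subpolytope $Q\ni N-1$ of the contraction $N\to N-1$ lifts to a subpolytope $Q$, $Q-(N-1)+N$, or $Q+N$.

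This fails for the following triangulation of $C(7,3)$:
$$1345,\ 1356,\ 3456,\ 1367,\ 3467,\ 4567,\ 1237 .$$
(In the order listed, these flip the fan at $1$ of a heptagon to the fan at $7$.) Its contraction $7\to6$ contains $1236$ and $1356$, which triangulate $Q=\{1,2,3,5,6\}$. The only original simplices inside $Q+7$ are $1237$, $1356$ and $1367$, and none of the three candidates is triangulated. Our proofs do not depend on this diagnosis.

## 5. Boards

A *board* has a totally ordered set of *directions* $\{1,\dots,g\}$. Its *vertices* are the sets of directions. Each vertex has type $+$, $-$ or *free*. Two distinct free vertices are designated the *source* and the *sink*.

A *port* is a pair $(v,d)$ of a vertex and a direction. A *state* is a $\{0,1\}$-valued function $p$ on ports satisfying the following conditions.

- **(S1)** $p(v,\cdot)$ is nondecreasing if $v$ has type $+$, nonincreasing if $v$ has type $-$, and monotone if $v$ is free.
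- **(S2)** $p(v,d)\le p(v+d,d)$ whenever $d\notin v$.
- **(S3)** $p$ is $1$ on all ports of the source and $0$ on all ports of the sink.

States are ordered pointwise.

**Theorem 8.** *For every board there are consistent functions $f_0\subseteq f_1$ on the $(2g+2)$-subsets of a $(4g+4)$-set with the following properties.*

*(a) Every common carrier $u$ of $f_0,f_1$ determines a state $p_u$, and $u\subseteq u'$ implies $p_u\supseteq p_{u'}$.*

*(b) Every state $p$ determines a common carrier $u_p$ with $p_{u_p}=p$, and $p\subseteq p'$ implies $u_{p'}\le u_p$.*

*(c) If $u_p(K)$ depends on $p$, then the line $K$ is identically $0$ in $f_0$ and identically $1$ in $f_1$.*

*Proof.* **Step 1: embedding the board.** Let $E_0=\{0,\dots,4g+1\}$. Block $d$ is $\{4d-3,\dots,4d\}$. It has *outer pair* $\{4d-3,4d\}$ and *inner pair* $\{4d-2,4d-1\}$.

For a vertex $v$, let $K_v$ be the union of the inner pairs for $d\in v$ and the outer pairs for $d\notin v$. All the $K_v$ have the same sum $\sigma$. In the rest of the proof, $L,K,J,I$ denote subsets of $E_0$ of sizes $2g-1,\ 2g,\ 2g+1,\ 2g+2$.

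A *threshold function* is a function $\lambda$ with $\lambda(K)=0$ when $\sum K<\sigma$ and $\lambda(K)=1$ when $\sum K>\sigma$. All its lines are nondecreasing. For $\varepsilon=0,1$, let $\lambda_\varepsilon$ be the threshold function with $\lambda_\varepsilon(K_v)=1$, $0$ or $\varepsilon$ according as $v$ has type $+$, $-$ or free, and with value $0$ on all other sets of sum $\sigma$. Call $K$ *frozen* if $\lambda_0(K)=\lambda_1(K)$.

Call the sets $K_v+j$ *standard*. Each has a unique such expression. The line $K_v$ consists of a left end $K_v+0$, then two sets for each of the ports $(v,1),\dots,(v,g)$, then a right end $K_v+(4g+1)$.

Fix $d\notin v$ and relabel block $d$ as $1,2,3,4$. Suppressing the other blocks, the sets of port $(v,d)$ are $124$ and $134$, and those of port $(v+d,d)$ are $123$ and $234$. The lines $12$ and $13$ have sum below $\sigma$, and $24$ and $34$ have sum above $\sigma$. So $\Gamma(\lambda_\varepsilon)$ contains all four arrows from the sets of $(v,d)$ to the sets of $(v+d,d)$. Call these *crossing arrows*.

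To control the other arrows, define
$$\Phi(t)=\sum_{d=0}^g\max\left(0,\ t-4d-\tfrac12\right),\qquad \Psi(J)=\Phi\Big(\sum J-\sigma\Big)-\sum_{j\in J}\Phi(j).$$
On a line $K$ with $\delta=\sum K-\sigma$, we have
$$\Psi(K+j)=\Phi(j+\delta)-\Phi(j)+\text{const}.$$
Since $\Phi$ is convex, $\Psi$ never decreases along an arrow of $\Gamma(\lambda_\varepsilon)$. Since $\Phi$ is affine on each block, $\Psi$ takes a single value $\Psi_0$ on all standard sets.

Consider an arrow $K+x\to K+y$ that preserves $\Psi$, where $K+x=K_v+j$ is standard and $K\neq K_v$. Then $\delta=j-x\ne0$. The equality $\Phi(x+\delta)-\Phi(x)=\Phi(y+\delta)-\Phi(y)$ forces $\Phi$ to be affine on the convex hull of $x,y,x+\delta,y+\delta$. So $x,y,j$ lie in one block, and the arrow is a crossing arrow.

For a family $S$ of standard sets, let $M_S$ be the indicator function of $\{\Psi>\Psi_0\}\cup S$. We have shown:

$(*)$ *If $S$ is closed under crossing arrows, then $\lambda_\varepsilon$ orients $M_S$ on every line other than the lines $K_v$.*

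**Step 2: the functions.** Define $a_0,a_1,b_0,b_1$ to be $M_S$ for the following families $S$:

- for $a_0$, only the left end of the source line;
- for $a_1$, only the right end of the source line;
- for $b_0$, all standard sets except the right end of the sink line;
- for $b_1$, all standard sets except the left end of the sink line.

Then $\lambda_\varepsilon$ orients $a_\varepsilon$ and $b_\varepsilon$, and $a_i\subseteq b_j$ for all $i,j$.

Let $E=\{\bot\}\cup E_0\cup\{\top\}$, with $\bot$ least and $\top$ greatest. Define $f_0$ and $f_1$ as follows.

| | $I$ | $\bot+J$ | $J+\top$ | $\bot+K+\top$ |
|---|---|---|---|---|
| $f_0$ | $0$ | $a_0(J)$ | $1-b_0(J)$ | $\lambda_0(K)$ |
| $f_1$ | $1$ | $b_1(J)$ | $1-a_1(J)$ | $\lambda_1(K)$ |

Clearly $f_0\subseteq f_1$. Their lines are listed below, and all are monotone.

| line | in $f_0$ | in $f_1$ |
|---|---|---|
| $J$ | $a_0(J),0,\dots,0,1-b_0(J)$ | $b_1(J),1,\dots,1,1-a_1(J)$ |
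| $\bot+K$ | $a_0(K+\cdot),\ \lambda_0(K)$ | $b_1(K+\cdot),\ \lambda_1(K)$ |
| $K+\top$ | $\lambda_0(K),\ 1-b_0(K+\cdot)$ | $\lambda_1(K),\ 1-a_1(K+\cdot)$ |
| $\bot+L+\top$ | $\lambda_0(L+\cdot)$ | $\lambda_1(L+\cdot)$ |

**Step 3: from carriers to states.** Let $u$ be a common carrier and put $M(J)=1-u(J)$. The lines $J$ show that $a_i\subseteq M\subseteq b_j$ for all $i,j$. The line $K$ of $u$ is
$$u(\bot+K),\quad 1-M(K+\cdot),\quad u(K+\top), \tag{3}$$
so $M$ is consistent.

Suppose $K$ is frozen with value $1$. If $a_0$ is identically $1$ on the line $K$, so is $M$. Otherwise the line $\bot+K$ of $f_0$ forces $u(\bot+K)=1$. In either case $M(K+\cdot)$ is nondecreasing. If $K$ is frozen with value $0$, the same argument with $b_1$ and $f_1$ shows that $M(K+\cdot)$ is nonincreasing. So $\lambda_0$ orients $M$ on all frozen lines.

Let $p_u(v,d)$ be the value of $M$ on the first set of port $(v,d)$. We have just proved (S1), and the crossing arrows give (S2). Since $M$ is $1$ at both ends of the source line and $0$ at both ends of the sink line, monotonicity gives (S3). This proves (a).

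**Step 4: from states to carriers.** Call $M=M_S$ *admissible* if it is consistent, is oriented by $\lambda_0$ on frozen lines, is $1$ on the source line, and is $0$ on the sink line. For such an $M$, define $u=u^M$ as follows.

- Put $u(J)=1-M(J)$ and $u(\bot+L+\top)=1$.
- If $K$ is frozen, put $u(\bot+K)=\lambda_0(K)$ and $u(K+\top)=1-\lambda_0(K)$.
- Otherwise, let the first and last entries of (3) repeat their neighbours.

The lines (3) are monotone. The functions $u(\bot+\cdot)$ and $1-u(\cdot+\top)$ are threshold functions, so the remaining lines of $u$ are monotone too. Thus $u$ is consistent.

By the second table, $u$ orients $f_0$ and $f_1$ on the lines $J$ and $\bot+L+\top$. It also does so on $\bot+K$ and $K+\top$ when $K$ is frozen. For a free vertex $v$, there are three cases for the lines $\bot+K_v$ and $K_v+\top$.

- If $v$ is the source, they are nonincreasing and $u$ has value $0$ on both.
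- If $v$ is the sink, they are nondecreasing and $u$ has value $1$ on both.
- Otherwise, they are identically $0$ in $f_0$ and identically $1$ in $f_1$.

So $u^M$ is a common carrier. Its only values that can depend on $M$ are those in the third case, and the values $u(J)$ for standard $J$ off the source and sink lines. These satisfy (c).

Given a state $p$, give both sets of port $(v,d)$ the value $p(v,d)$. Give the left and right ends of the line $K_v$ the values $p(v,1)$ and $p(v,g)$. By $(*)$ this defines an admissible $M_p$. Put $u_p=u^{M_p}$; then $p_{u_p}=p$.

Finally, let $p\subseteq p'$. Two comparable monotone $0/1$ sequences are monotone in a common direction, so some threshold function agreeing with $\lambda_0$ on frozen sets orients both $M_p$ and $M_{p'}$. Lemma 1(b) joins them by a single-step sequence of admissible functions.

Each step lowers either one value of $u^M$, or two values at one end of a line (3) with $K$ not frozen. In the latter case, one of the two orders of making the changes keeps (3) monotone. The value at $\bot+K$ or $K+\top$ does not affect the monotonicity of any other line, because $\sum K=\sigma$. Hence $u_{p'}\le u_p$. ∎

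**Corollary 9.** *Put $T_i=T(f_i)$. The board has a state if and only if $H(T_0,T_1)\neq\emptyset$. The opposite of the poset of states is a retract of $H(T_0,T_1)$.*

*Proof.* The first assertion follows from Lemma 1 and Theorems 6 and 8. For the second we may assume that states exist.

Write $T(u_p)=c_-+c_p+c_+$, sorting its simplices $Z$ according as $(\hat f_0[Z],\hat f_1[Z])$ is $(1,1)$, $(0,1)$ or $(0,0)$. By Lemma 2, $c_p\in H(T_0,T_1)$, and $c_\pm$ are as in Theorem 6.

Whether $Z$ occurs in $T(u_p)$ depends only on the values $\hat u_p[Z+v]$. If one of these depends on $p$, Theorem 8(c) gives $(\hat f_0[Z],\hat f_1[Z])=(0,1)$. So $c_-$ and $c_+$ do not depend on $p$. Use them to define $\rho$.

If $p\subseteq p'$, then $u_{p'}\le u_p$. By Lemmas 1 and 2, $c_p-c_{p'}=T(u_p)-T(u_{p'})$ is the boundary of a nonnegative chain. Thus $p\mapsto c_p$ reverses order. So does $c\mapsto p_{\rho(c)}$. Their composite is the identity on states, because $\rho(c_p)=\pi T(u_p)=u_p$. ∎

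**Example 10.** The board with $g=1$, source $\emptyset$ and sink $\{1\}$ has no state. So it gives $f_0\subseteq f_1$ with $f_0\not\le f_1$ in $B(8,3)$. Explicitly, $E_0=\{0,\dots,5\}$, and we put
$$G=\{012,013,245,345\},\qquad S=\{014,124,134,145,023,123,234,235\}.$$
The functions in the first table are the indicators of
$$a_0=G\cup\{014\},\quad a_1=G\cup\{145\},\quad b_0=(G\cup S)\setminus\{235\},\quad b_1=(G\cup S)\setminus\{023\},$$
$$\lambda_0=\{ij:i+j>5\},\qquad\lambda_1=\lambda_0\cup\{14,23\}.$$

The obstruction can be seen directly. A function $M$ as in Step 3 contains $014$ and $145$, hence $124$ and $134$. The lines $12$ and $34$ then force $123$ and $234$. But $M$ omits $023$ and $235$, so its line $23$ reads $0,1,1,0$, which is not monotone.

## 6. Programming a board

A *program* consists of a totally ordered set of *data directions* and nonempty families $\mathcal Y_0=\{\emptyset\},\mathcal Y_1,\dots,\mathcal Y_r$ of sets of data directions. The members of these families are called *registers*. All members of $\mathcal Y_i$ have the same size $n_i$, with $n_0<n_1<\dots<n_r$, and $|\mathcal Y_r|=1$.

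Each step from $\mathcal Y_i$ to $\mathcal Y_{i+1}$ is of one of three kinds, and imposes constraints on a $0/1$ labelling $s$ of the registers.

- **Wire.** The families are arbitrary. We require $s(y)\le s(y')$ whenever $y\in\mathcal Y_i$ is contained in $y'\in\mathcal Y_{i+1}$.
- **Split.** There are directions $\alpha<\beta<\gamma$ not occurring in $\mathcal Y_i$, and $\mathcal Y_{i+1}=\{y+\alpha+\beta,\ y+\beta+\gamma: y\in\mathcal Y_i\}$. We require $s(y)\le\max(s(y+\alpha+\beta),s(y+\beta+\gamma))$.
- **Merge.** There are a family $\mathcal Z$ and directions $\alpha<\beta<\gamma$ not occurring in it, with $\mathcal Y_i=\{z+\alpha,\ z+\gamma:z\in\mathcal Z\}$ and $\mathcal Y_{i+1}=\{z+\alpha+\beta+\gamma:z\in\mathcal Z\}$. We require $\min(s(z+\alpha),s(z+\gamma))\le s(z+\alpha+\beta+\gamma)$.

A *run* is a labelling that satisfies all the constraints, is $1$ on $\mathcal Y_0$, and is $0$ on $\mathcal Y_r$.

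**Lemma 11.** *The poset of runs is a retract of the poset of states of a board whose directions are the data directions and $r$ others.*

*Proof.* Add *walls* $w_1<\dots<w_r$, smaller than all data directions. Write $\langle i,y\rangle=\{w_1,\dots,w_i\}\cup y$. Assign types as follows.

- The source is $\emptyset$. The sink is $\langle r,y\rangle$, where $\mathcal Y_r=\{y\}$.
- $\langle i,y\rangle$ has type $-$ if $|y|<n_i$ or $y\in\mathcal Y_{i+1}$.
- If the step from $\mathcal Y_i$ is a split, then for $y\in\mathcal Y_i$ the vertex $\langle i,y+\beta\rangle$ is free and $\langle i,y+\alpha\rangle$ has type $-$.
- If it is a merge, then for $z\in\mathcal Z$ the vertex $\langle i,z+\alpha+\gamma\rangle$ is free and $\langle i,z+\alpha+\beta\rangle$ has type $-$.
- All other vertices have type $+$.

Draw an arrow between ports for each inequality in (S2), and for each inequality in (S1) at a non-free vertex. A path of arrows adds one direction at a time. It must leave a $+$ vertex by a larger direction than it entered by, and a $-$ vertex by a smaller one.

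The *register port* of $y\in\mathcal Y_i$, for $i\ge1$, is $(\langle i,y\rangle,w_i)$.

*From states to runs.* Read off the values at the register ports, and put $s(\emptyset)=1$. A value $1$ at $y\in\mathcal Y_i$ forces the value $1$ at all data ports of $\langle i,y\rangle$. A value $1$ at any data port of $\langle i,y'\rangle$, with $y'\in\mathcal Y_{i+1}$, forces $s(y')=1$.

In a wire step, the path adding the elements of $y'\setminus y$ in increasing order gives the constraint. In a split or merge, the constraint follows because at the free vertex the value at $\beta$ lies between the values at $\alpha$ and $\gamma$.

*From runs to states.* Call register ports and ports of free vertices *terminals*. Given a run $s$, prescribe $s$ on the register ports, $1$ on the source and $0$ on the sink. At each other free vertex, prescribe a value $A$ on all directions below $\beta$ and a value $C$ on all directions above $\beta$, as follows.

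- In a split, $A=s(y+\alpha+\beta)$ and $C=s(y+\beta+\gamma)$, with $\max(A,C)$ at $\beta$.
- In a merge, $A=s(z+\gamma)$ and $C=s(z+\alpha)$, with $\min(A,C)$ at $\beta$.

Let $p$ be the indicator of the ports reachable from terminals with prescribed value $1$. It depends monotonically on $s$. It remains to show that $p$ has the prescribed values on all terminals, for then $p$ is a state from which we read off $s$.

So consider a path from a terminal at $\langle i,y\rangle$ to the next terminal it meets. We must show that the prescribed value does not decrease. We may assume that $i<r$, so that $n_i\le|y|<n_{i+1}$.

If the first wall added is $w_j$ with $j>i+1$, the path then meets only $+$ vertices and never adds $w_{i+1}$. So it meets no terminal.

Suppose the first wall added is $w_{i+1}$, at the vertex $\langle i,y'\rangle$. If $|y'|<n_{i+1}$, the path enters a $-$ vertex with no smaller direction available, and stops without meeting a terminal. If $|y'|\ge n_{i+1}$, the previous direction was a data direction. Then $\langle i,y'\rangle$ has type $-$, so $y'\in\mathcal Y_{i+1}$, and the path ends at its register port.

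Thus the path ends at a free vertex of the current step, or at the register port of some $y'\in\mathcal Y_{i+1}$ containing $y$. This settles wire steps.

In a split, neither route around the free vertex is a path: the vertex $\langle i,y+\alpha\rangle$ has type $-$ and $\langle i,y+\gamma\rangle$ has type $+$, so neither can be left by $\beta$. In a merge, $\langle i,z+\alpha+\beta\rangle$ has type $-$ and cannot be left by $\gamma$, while $\langle i,z+\beta+\gamma\rangle$ has type $+$ and cannot be left by $\alpha$. The only remaining paths are the direct ones into and out of the free vertex. Along these the prescribed values do not decrease, because $s$ is a run. ∎

**Lemma 12.** *For every monotone $\varphi$, there is a program with $O(\log|\varphi|)$ steps and data directions whose poset of runs has $\operatorname{Sol}(\varphi)$ as a retract.*

*Proof.* We first show how to *connect* the current registers $y_a$ to new registers, indexed by $b$, along a nonempty relation $R$. Choose distinct nonempty sets $c_b$ of equal size in fresh directions, and call them *codes*. Logarithmically many directions suffice. Let $W$ be the union of the $y_a$ together with one further fresh direction. Take two wire steps, with families
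$$\{y_a\cup c_b: aRb\}\qquad\text{and}\qquad\{W\cup c_b\}_b .$$
They force $s(y_a)\le s(W\cup c_b)$ whenever $aRb$. Conversely, if these inequalities hold, we may label $y_a\cup c_b$ by $s(y_a)$.

Adding two new variables with unit clauses, we may assume that $\varphi$ has clauses of both signs. Pad all clauses to a common length $2^h$ by repeating literals. The program is as follows.

1. Connect $\mathcal Y_0$ to one register for each positive clause.
2. Split $h$ times, obtaining one register for each positive literal occurrence.
3. Create one register for each variable, connecting each positive occurrence to its variable.
4. Connect each variable to one register for each of its negative occurrences. As the code of an occurrence, use a code for its clause together with one of $\alpha_j,\gamma_j$ for each $j\le h$.
5. Merge $h$ times, using fresh directions $\beta_j$ between $\alpha_j$ and $\gamma_j$. This gives one register for each negative clause.
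6. Connect all of these to the last register.

In any run, the values at the variable registers satisfy $\varphi$. Conversely, a satisfying assignment extends to a run: label occurrences by their variables, label the split trees by disjunctions, and label the merge trees by conjunctions. This extension is order-preserving. ∎

## 7. Proofs of the main results

**Theorem B.** Combine Lemmas 12 and 11 with Theorem 8, Corollary 9 and Theorem 6. The board has $g=O(\log|\varphi|)$ directions. With $n=4g+4$ and $m=2g+2$, we get $N=8g+8$ and $D=6g+4$. Every object in the construction is computed from its definition in time $2^{O(g)}\operatorname{poly}(|\varphi|)$, which is polynomial. ∎

**Corollary C.** For a nonempty complex on the vertices $1,\dots,k$, take the clause $x_1\vee\dots\vee x_k$ and, for each nonface $A$, the clause $\bigvee_{i\in A}\neg x_i$. Then $\operatorname{Sol}(\varphi)$ is the poset of nonempty faces, and Theorem B applies. For a complex consisting of two points, the hom-poset is disconnected, so it has no least or greatest element. ∎

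**Corollary D.** Satisfiability of monotone formulas is NP-complete: in any CNF formula, replace $\neg x$ by a new variable $x'$ and add the clauses $x\vee x'$ and $\neg x\vee\neg x'$. Theorem B therefore gives hardness.

By (1), a sequence of increasing flips from $T_0$ to $T_1$, or a chain in $H(T_0,T_1)$, has at most $N|T_1|$ terms. So both problems about triangulations are in NP. For higher Bruhat orders, a single-step sequence is a certificate. ∎

**Corollary E.** We use the following known facts. A facial interval is the product of the orders belonging to the cells of its subdivision. The proper part of $B(n,d)$ has the homotopy type of $S^{n-d-2}$ [Ra]. The proper part of either order on the triangulations of $C(n,D)$ has the homotopy type of $S^{n-D-3}$ [ERR].

It follows that a facial open interval is empty only for a single flip. It is disconnected only for a *square*, formed by two independent flips, or for a *polygon*, coming from one cell with $d+2$ generators or $D+3$ vertices.

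Take $\varphi=(x\vee y)\wedge(\neg x\vee\neg y)$, which has two incomparable solutions. We label maximal chains by solutions.

A maximal chain of $[T_0,T_1]$ in the order $\le_1$ gives an element of $H(T_0,T_1)$, and hence a solution. Both labels occur, since Lemma 2 realizes each $c_p$ by flips. Changing the chain within a square leaves the element of $H$ unchanged. Changing it within a polygon on the vertex set $Y$ changes that element by a multiple of $\partial Y$. In either case the two elements are comparable, so the label is unchanged.

A maximal chain of $[f_0,f_1]$, extended by fixed chains down to $0$ and up to $1$, gives a carrier $u$ by Lemma 1(c), and hence a solution. This solution depends only on the values $u(J)$ for $J\subseteq E_0$. These are determined inside $[f_0,f_1]$, where at least two entries of each line $J$ change. So both labels occur, by Lemma 1(b) applied to the carriers $u_p$. A change within a square or polygon alters at most one value of $u$, so it preserves the label.

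In either poset, choose two differently labelled maximal chains that agree outside a subinterval $[A,B]$, with $[A,B]$ minimal. Fix their common outer part. If two maximal chains of $[A,B]$ share an interior element $X$, one can be changed into the other first within $[A,X]$ and then within $[X,B]$. By minimality they have the same label.

Every element of $(A,B)$ therefore has a well-defined label. Comparable elements have the same label, and both labels occur. Hence $(A,B)$ is disconnected. It is not a square or a polygon, so it is not facial.

Finally, Theorem A shows that some cover relation of $\le_2$ is not a flip. Its open interval is empty, so it is neither contractible nor facial. ∎

We do not know whether $10$ is the least dimension in which $\le_1$ and $\le_2$ differ, or whether comparability is NP-hard in some fixed dimension.

## References

[AM] D. Ara, G. Maltsiniotis, *Le type d'homotopie de la ∞-catégorie associée à un complexe simplicial*, arXiv:1503.02720.

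[ER] P. Edelman, V. Reiner, *The higher Stasheff–Tamari posets*, Mathematika 43 (1996).

[ERR] P. Edelman, J. Rambau, V. Reiner, *On subdivision posets of cyclic polytopes*, European J. Combin. 21 (2000).

[KV] M. Kapranov, V. Voevodsky, *Combinatorial-geometric aspects of polycategory theory: pasting schemes and higher Bruhat orders*, Cahiers Topologie Géom. Différentielle Catég. 32 (1991).

[Ma] T. Marc, *Computing distances in braid-move graphs, higher Bruhat orders, and oriented-matroid mutation graphs is NP-hard*, arXiv:2610.03808.

[Mc] T. McConville, *Homotopy type of intervals of the second higher Bruhat orders*, Order 35 (2018).

[MS] Yu. Manin, V. Schechtman, *Arrangements of hyperplanes, higher braid groups and higher Bruhat orders*, Adv. Stud. Pure Math. 17 (1989).

[P] D. Poliakova, *Homotopy types of intervals in corank-three higher Bruhat orders*, arXiv:2607.21420.

[Ra] J. Rambau, *A suspension lemma for bounded posets*, J. Combin. Theory Ser. A 80 (1997).

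[Re] V. Reiner, *The generalized Baues problem*, MSRI Publications 38 (1999).

[RR] J. Rambau, V. Reiner, *A survey of the higher Stasheff–Tamari orders*, in *Associahedra, Tamari Lattices and Related Structures*, Birkhäuser, 2012.

[S] R. Steiner, *Orientals*, Contemp. Math. 431 (2007).

[T] H. Thomas, *Maps between higher Bruhat orders and higher Stasheff–Tamari posets*, arXiv:math/0212097.

[W1] N. J. Williams, *The two higher Stasheff–Tamari orders are equal*, J. Eur. Math. Soc. 28 (2026), 1391–1442; arXiv:2106.01050.

[W2] N. J. Williams, *The first higher Stasheff–Tamari orders are quotients of the higher Bruhat orders*, arXiv:2012.10371.

[Z] G. M. Ziegler, *Higher Bruhat orders and cyclic hyperplane arrangements*, Topology 32 (1993).
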